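# The instability of Cauchy horizons in the black holes of a charged scalar field

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Determinism in general relativity depends on whether the maximal globally hyperbolic development of generic initial data can be continued. The Reissner–Nordström and Kerr developments continue smoothly across a Cauchy horizon inside the black hole. Penrose's conjecture [12] that this behaviour is exceptional is known as strong cosmic censorship. We study it for the spherically symmetric self-gravitating charged scalar field, for which it is formulated in [8] and [15].

The unknowns are a metric $g$, a Maxwell field $F=dA$ and a complex field $\phi$ of charge $e\in\mathbb R$ and mass $\mathfrak m\ge0$. With $D=\nabla+ieA$, the equations are

$$(1.1a)\qquad \mathrm{Ric}-\tfrac12(\mathrm{tr}\,\mathrm{Ric})\,g=2T,\qquad \nabla^\beta F_{\alpha\beta}=e\,\mathrm{Im}(\phi\overline{D_\alpha\phi}),\qquad D^\alpha D_\alpha\phi=\mathfrak m^2\phi,$$

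$$(1.1b)\qquad T_{\alpha\beta}=F_{\alpha\mu}F_\beta{}^\mu+\mathrm{Re}(D_\alpha\phi\overline{D_\beta\phi})-g_{\alpha\beta}\left(\tfrac14F_{\mu\nu}F^{\mu\nu}+\tfrac12D^\mu\phi\overline{D_\mu\phi}+\tfrac12\mathfrak m^2|\phi|^2\right).$$

For a real field with $e=\mathfrak m=0$, Dafermos [3] showed that the Cauchy horizon is singular if the field obeys upper and lower bounds on the event horizon. Luk and Oh [10] then proved for that model that generic admissible data with two asymptotically flat ends have no future $C^2$ extension.

For the charged field, Kommemi [8] determined the possible future boundaries of the development. Van de Moortel [14], [15] proved that the Cauchy horizon issuing from timelike infinity is $C^2$-inextendible. He assumes that the exterior settles down to a subextremal Reissner–Nordström solution, with upper and lower bounds on the rate. To our knowledge these assumptions have not been derived from general Cauchy data. Late-time tails are known for the linear equation [6], while subextremality can actually fail [7].

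Here we prove generic inextendibility for Cauchy data of arbitrary size and for every $e$, with no hypothesis on the evolution. The data are smooth, and their topology controls $r^p$ times the derivatives of $r\phi$ in $L^2(dr)$, where $r$ is the area radius. The main result, Theorem 4.1, gives the following.

*For the massless charged field with two ends, a dense $G_\delta$ set of admissible data has no future $C^2$ extension if $p<1$. For every finite $p$, a dense $G_\delta$ set has no future $C^k$ extension with $k\ge2$, $k>2p$. With one end, the only remaining way to extend is through a Cauchy horizon issuing from the center.*

The range $p<1$ allows any fall-off of $\phi$ short of $r^{-2}$. For a field of any mass we obtain two further results. If only finitely many derivatives are weighted, generic data have no smooth future extension. In each of our topologies, including that of the Schwartz class, a generic development can be $C^2$-extended across the Cauchy horizon issuing from timelike infinity only if the blue-shift along some ray is merely polynomial, as in an extremal black hole.

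We do not exclude this last possibility when $p\ge1$ or $\mathfrak m>0$, and we do not claim that the generic set is open. Nor do we treat Cauchy horizons issuing from the center. Their instability, in classes of low regularity, is the subject of [2] and [1].

The proof sends in a weak, short pulse at a late advanced time. The technique of perturbing only outside an incoming cone, and controlling a thin adjacent strip by the blue-shift along that cone, is due to Christodoulou [2]; see also Liu and Li [9]. The reduction to countably many curvature bounds, each violated by a late wave packet, is used near subextremal Kerr data in [11], where it is combined with a global analysis of the background. Soft arguments for linear fields appear in [5]. The new point is that no such analysis is needed. If the blue-shift factor is $1/h$, then for the massless field every coefficient met by the pulse, from the initial hypersurface to the interior of the black hole, is bounded by a power of $\log(1/h)$.

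We now set up the problem. The initial manifold $\Sigma$ is $\mathbb R^3$ or $\mathbb R\times S^2$, with radial coordinate $\rho\in[0,\infty)$ or $\rho\in\mathbb R$. A *datum* $\vartheta$ is a smooth rotationally invariant solution of the constraints without magnetic charge, in a gauge where the pullback of $A$ to $\Sigma$ vanishes. Let $\mathcal M$ be its maximal globally hyperbolic development, and let $\mathcal Q$ be the quotient of the future of $\Sigma$ by the rotations. We write

$$(1.2)\qquad g=-\Omega^2du\,dv+r^2g_{S^2},\qquad F=\frac{Q\,\Omega^2}{2r^2}\,du\wedge dv,$$

with $u=-\rho$, $v=\rho$ on $\Sigma$ and, when there is one end, $u=v$ on the center $\Gamma$. Then $\mathcal Q$ is a relatively open subset of $\{u+v\ge0\}$, or of $\{u+v\ge0,\ u\le v\}$, which contains the causal past of each of its points. The curves $u=\mathrm{const}$ are called *outgoing rays*, and the curves $v=\mathrm{const}$ *incoming rays*.

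Set

$$\lambda=\partial_vr,\quad \nu=\partial_ur,\quad \theta=rD_v\phi,\quad q=Q/r,\quad P=q^2+\mathfrak m^2r^2|\phi|^2 .$$

We shall use the following consequences of (1.1):

$$(1.3a)\qquad \partial_u(r\lambda)=\partial_v(r\nu)=-\tfrac14\Omega^2(1-P),$$

$$(1.3b)\qquad \partial_u(\nu/\Omega^2)=-r|D_u\phi|^2/\Omega^2,\qquad \partial_v(\lambda/\Omega^2)=-r|D_v\phi|^2/\Omega^2,$$

$$(1.3c)\qquad \partial_uQ=-er^2\,\mathrm{Im}(\phi\overline{D_u\phi}),\qquad \partial_vQ=er\,\mathrm{Im}(\phi\bar\theta),$$

$$(1.3d)\qquad D_u\theta=-\lambda D_u\phi+\tfrac14\Omega^2(ieq-\mathfrak m^2r)\phi,$$

$$(1.3e)\qquad D_v(rD_u\phi)=-\nu\theta/r-\tfrac14\Omega^2(ieq+\mathfrak m^2r)\phi .$$

The Hawking mass $m$, defined by $1-2m/r=-4\lambda\nu/\Omega^2$, satisfies

$$(1.4)\qquad 2\partial_um=\nu P-4\lambda r^2|D_u\phi|^2/\Omega^2,\qquad 2\partial_vm=\lambda P-4\nu|\theta|^2/\Omega^2 .$$

Where $\nu<0$ we put $\kappa=\Omega^2/(4|\nu|)$ and $M=2m\kappa$. Then

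$$(1.5)\qquad \lambda=\kappa-\frac Mr,\qquad \partial_u\log\kappa=\frac{r|D_u\phi|^2}{\nu},\qquad \partial_uM=\kappa\left(\nu P+\frac{r^2|D_u\phi|^2}{\nu}\right).$$

Thus $\kappa$ and $M$ are nonincreasing along incoming rays, even in the trapped region.

A datum is *admissible* if $\nu<0$ for $\rho\ge0$ and, when there are two ends, $\lambda<0$ for $\rho\le0$. Up to the choice of the origin of $\rho$, these are the conditions of [8], [10], [15].

LEMMA 1. *For admissible data, $\nu<0$ and $m\ge0$ in $\mathcal Q\cap\{v\ge0\}$. With two ends, $\lambda<0$ in $\mathcal Q\cap\{u\ge0\}$.*

*Proof.* The signs of $\nu$ and $\lambda$ follow from (1.3b). Let $v\ge0$. Where $\lambda\le0$ we have $2m\ge r$, and on $\Gamma$ we have $m=0$. Where $\lambda>0$, (1.4) gives $\partial_vm\ge0\ge\partial_um$. Hence $m\ge0$ on $\Sigma\cap\{\rho\ge0\}$. If $\lambda>0$ at a point, then by (1.3b) $\lambda>0$ along the outgoing ray to its past. That ray therefore starts on $\Gamma$ or on $\Sigma\cap\{\rho\ge0\}$, and $m$ is nondecreasing along it up to the given point. ∎

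We fix $\rho_0>0$ and require $r=|\rho|$ for $|\rho|\ge\rho_0$. On this part of $\Sigma$ let

$$\psi=r\phi,\qquad \pi=r(D_u\phi+D_v\phi),\qquad K=(\lambda+\nu)/\Omega .$$

For real $p\ge0$ and an integer $j\ge2$, let $\mathcal D^{p,j}$ be the set of admissible data for which

$$(1.6)\qquad \|(\psi,\pi,K)\|_{p,j}=\sum_{i=0}^j\left(\|r^p\partial_\rho^i\psi\|+\|r^p\partial_\rho^i\pi\|+\|r^i\partial_\rho^iK\|\right)<\infty,$$

the norms being those of $L^2(|\rho|\ge\rho_0;\,d\rho)$. Convergence in $\mathcal D^{p,j}$ means smooth convergence on compact sets together with convergence in (1.6). We also allow $p=\infty$ or $j=\infty$, by using the norms for all finite values of that index.

On the end $\rho\ge\rho_0$, with a prime denoting $\partial_\rho$, we have

$$(1.7)\qquad 2\nu=\Omega K-1,\quad 2\theta=\pi+r\phi',\quad 2rD_u\phi=\pi-r\phi',\quad \Omega^{-2}=1-\frac{2m}r+K^2 .$$

The momentum constraint determines the radial component of the second fundamental form algebraically. The other two constraints then read

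$$(1.8)\qquad Q'=e\,\mathrm{Im}(\psi\bar\pi),\qquad 2m'=P+\Omega^{-2}\left(|\pi|^2+|r\phi'|^2\right)-2\Omega^{-1}K\,\mathrm{Re}(\bar\pi\,r\phi').$$

By (1.6), $\psi$, $\pi$, $r\phi'$ and $K$ tend to zero at infinity, and $Q$ is bounded. Since $m\ge0$, $\Omega^{-2}$ is bounded, so $m'$ is integrable. Consequently $m$ is bounded on the end, and

$$(1.9)\qquad \Omega\to1,\quad \nu\to-\tfrac12,\quad \kappa\to\tfrac12\qquad\text{as }\rho\to\infty .$$

## 2. The instability theorem

We use the following extension principle, proved in [8] for either topology.

THEOREM\*. *Suppose that a rectangle $[u',u_1]\times[v',v_1]$, with its future vertex removed, lies in $\mathcal Q$ and has finite volume. If $r$ is bounded above and below on it by positive constants, then $(u_1,v_1)\in\mathcal Q$.*

LEMMA 2. *If $r$ stays away from zero toward the future end of an outgoing ray, then $v\to\infty$ along the ray.*

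*Proof.* Suppose that the ray $u=u_0$ ends at $v_1<\infty$. Let $u_1=\sup\{u:(u,v_1)\in\mathcal Q\}$. Then $-v_1<u_1\le u_0$ and $(u_1,v_1)\notin\mathcal Q$. The rest of the causal past of this point lies in $\mathcal Q$.

Suppose first that $\nu(u',v_1)<0$ for some $u'<u_1$. By (1.3b) we may take $u'$ close to $u_1$, and then $\nu<0$ for $u\ge u'$ and $v$ in some interval $[v',v_1]$. On the corresponding rectangle $r(u_0,v)\le r(u,v)\le r(u',v)$ for $v<v_1$. The monotonicity of $\kappa$ gives

$$\int\Omega^2du=\int4\kappa|\nu|\,du\le4(\kappa r)(u',v).$$

This contradicts Theorem\*.

Otherwise $\nu\ge0$ along $v=v_1$. By Lemma 1 there are then two ends, $v_1<0$, and $\lambda<0$ on a small rectangle. On it $r(u,v)\ge r(u,v_1)\ge r(-v_1,v_1)$ for $u<u_1$. The upper bounds for $r$ and for the volume follow as before, with $u$ and $v$ exchanged. This again contradicts Theorem\*. ∎

The vectorfield $L=\Omega^{-2}\partial_v$ is geodesic. Let $s$ be its parameter, so that $ds=\Omega^2dv$, and put

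$$(2.1)\qquad f=\tfrac12\mathrm{Ric}(L,L)=\frac{|\theta|^2}{r^2\Omega^4}.$$

Let $k\ge2$ be an integer. We call the ray $u=u_0$ *regular of order $k$* if it reaches $v=\infty$ in finite affine length, and $1/r$ and $L^{k-2}f$ are bounded on it for $v\ge|u_0|+1$. We call it *nondegenerate* if

$$(2.2)\qquad \liminf_{v\to\infty}\frac{\log\Omega^2(u_0,v)}{\log v}=-\infty,$$

and *degenerate* otherwise. Inside a Reissner–Nordström black hole, $\Omega^2$ decays exponentially in $v$ in the subextremal case, and like $v^{-2}$ in the extremal case.

THEOREM 2.1. *Let $\vartheta\in\mathcal D^{p,j}$, and let the ray $u=u_0$ be regular of order $k$. Assume one of the following:*

(a) *$\mathfrak m=0$ and $k>2p$;*

(b) *the ray is nondegenerate;*

(c) *$p$ and $j$ are finite and $k\ge k_0$, where $k_0$ depends only on $p$ and $j$.*

*Then for every $B>0$, every neighborhood of $\vartheta$ contains a datum for which $|L^{k-2}f|>B$ at some point of the ray $u=u_0$ with $v>|u_0|+1$.*

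We begin with the choice of an incoming cone. For large $v$ we have $r\ge r_0>0$ on the ray. By (1.3b), $r$ is a concave function of $s$, so it is also bounded above. Since $\int\Omega^2(u_0,v)\,dv<\infty$, there is a sequence of values $V\to\infty$ along which

$$(2.3)\qquad h:=\Omega^2(u_0,V)\le1/V .$$

In case (b) we choose the sequence so that $\log V/\log(1/h)\to0$. All limits below are taken along this sequence, and $V$ is taken large. By (1.3a), $\partial_v(r|\nu|)\le\Omega^2/4$, so $|\nu|$ is bounded on the ray. Therefore

$$(2.4)\qquad \kappa(u_0,V)\ge ch .$$

Here and below, $c$ and $C$ are positive constants which may depend on $\vartheta$, $u_0$ and the fixed parameters. They are independent of $V$ and of the numbers $a,\delta,\eta$ introduced below. Set

$$\ell=\log(1/h)\ge\log V,\qquad \Lambda=\ell+\mathfrak mV .$$

We write $X\lesssim Y$, or $X=O(Y)$, if $|X|\le C\Lambda^\gamma Y$ for some numerical exponent $\gamma$. If $r\le2V$, then $\mathfrak m^2$ times any fixed positive power of $r$ is $O(1)$. This is all that we need in order to handle the mass terms.

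On the incoming ray $v=V$, $-V\le u\le u_0$, we use $r$ as a parameter and put $\zeta=rD_u\phi/|\nu|$.

LEMMA 3. *On this ray,*

$$\phi\lesssim r^{-1/2},\qquad q\lesssim1,\qquad \int(|\zeta|^2+q^2)\,dr\lesssim1 .$$

*Proof.* By (1.4) and (1.5),

$$2\frac{dm}{dr}=P+\left(1-\frac{2m}r\right)|\zeta|^2,\qquad \frac{d\log\kappa}{dr}=\frac{|\zeta|^2}r .$$

Let $m_0\ge1$ bound $m$ on the end of $\Sigma$. Going inward from $r=V$, the first equation and a continuity argument give $m\le m_0$ as long as $r\ge4m_0$. Since $m\ge0$,

$$(2.5)\qquad \int_{r\ge4m_0}(|\zeta|^2+q^2)\,dr\le4m_0 .$$

The second equation, with (1.9) and (2.4), gives $\int|\zeta|^2r^{-1}dr\le C\ell$. Using this for $r\le4m_0$, we obtain $\int|\zeta|^2dr\le C\ell$ over the whole ray. Since $|d|\phi|/dr|\le|\zeta|/r$, the Schwarz inequality yields $|\phi|\le C(\ell/r)^{1/2}$.

By (1.3c),

$$\left|\frac{dQ}{dr}\right|\le|e|\,r|\phi||\zeta|,\qquad \left|\frac{d(q^2)}{dr}\right|\le2|e||\phi||q||\zeta|+\frac{2q^2}r .$$

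The second inequality and (2.5) give $q\lesssim1$ for $r\ge4m_0$. The first then gives the same bound on the rest of the ray, where $r_0\le r\le4m_0$. ∎

We next define the perturbation. Fix $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$ and $\chi(1/2)=1$. Let $a,\delta\in(0,1]$ and $\eta\in\mathbb C$, $|\eta|=1$, depend on $V$. We require

$$(2.6)\qquad \delta\Lambda^{\gamma_0}\to0,$$

where the numerical constant $\gamma_0>0$ exceeds twice each of the finitely many exponents $\gamma$ which occur in this section. These exponents do not depend on $\gamma_0$.

The datum $\tilde\vartheta$ agrees with $\vartheta$ for $\rho\le V$. For $\rho\ge V$ we keep $\psi$ and $K$, put

$$(2.7)\qquad \tilde\pi=\pi+2a\eta\,\chi\!\left(\frac{\rho-V}\delta\right),$$

and solve (1.8) outward from $\rho=V$. We write $\Delta X=\tilde X-X$.

Clearly $|\Delta Q|\le Ca\delta$. Replacing $\pi,Q$ by $\tilde\pi,\tilde Q$ changes the right side of the equation for $m$ by a function whose $L^1$ norm is at most $Ca\delta$. While $|\Delta m|\le1$, that right side has a Lipschitz constant in $m$ whose integral over $\rho\ge V$ is at most $C$. By Gronwall's inequality the solution is global, and $|\Delta m|\le Ca\delta$. From (1.7) we now have, on $\Sigma$,

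$$(2.8)\qquad \Delta\theta=\Delta(rD_u\phi)=a\eta\chi,\qquad |\Delta Q|+|\Delta\nu|+|\Delta\log\kappa|+|\Delta M|\le Ca\delta .$$

In particular $\tilde\vartheta$ is admissible and belongs to $\mathcal D^{p,j}$. For finite $p'\le p$ and $j'\le j$,

$$(2.9)\qquad \|\Delta(\psi,\pi,K)\|_{p',j'}\le CaV^{p'}\delta^{-j'} .$$

The two developments coincide for $v<V$. We compare them in the strip

$$S=\{(u,v):\ V\le v\le V+\delta,\ -v\le u\le u_0\},$$

which lies in $\mathcal Q$ because it is in the past of the ray. The outgoing ray labelled $u$ enters $S$ at its *base point* $(u,\max\{V,-u\})$. Let $R(u)$ and $n(u)$ be the unperturbed values of $r$ and $|\nu|$ there. Then $r_0\le R\le V+1$ and $n\,du\le|dR|$. Define

$$w=R^{-1/2}+|q(u,V)|,\quad W=w+|\zeta(u,V)|\qquad\text{for }u\ge-V,$$

$$w=R^{-1/2},\quad W=1\qquad\text{for }u<-V .$$

Lemma 3 and the inequality $\log V\le\ell$ give

$$(2.10)\qquad R^{-1}\lesssim w\lesssim1,\qquad w\le W,\qquad \int nW^2du\lesssim1,\qquad \int_{u<-V}nW^2du\le\delta .$$

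For both solutions we use in $S$ a gauge with $A_v=0$, and with $A_u=0$ on $\Sigma$. We choose it so that $\phi$ and $A_u$ are the same for the two solutions at the base points. Put

$$N=|\nu|/n,\qquad \xi=rD_u\phi/n,\qquad\text{so that}\quad \Omega^2=4\kappa Nn .$$

By (1.2), (1.3) and (1.5), each solution satisfies, along outgoing rays,

$$(2.11a)\qquad \partial_vr=\lambda=\kappa-\frac Mr,\qquad \partial_v\log N=\frac M{r^2}-\frac{\kappa P}r,$$

$$(2.11b)\qquad \partial_v\phi=\frac\theta r,\qquad \partial_vq=e\,\mathrm{Im}(\phi\bar\theta)-\frac{\lambda q}r,$$

$$(2.11c)\qquad \partial_v\xi=\frac{N\theta}r-\kappa N(ieq+\mathfrak m^2r)\phi,\qquad \partial_vA_u=-\frac{2n\kappa Nq}r,$$

and along incoming rays,

$$(2.12a)\qquad \partial_u\log\kappa=-\frac{n|\xi|^2}{rN},\qquad \partial_uM=-n\kappa\left(NP+\frac{|\xi|^2}N\right),$$

$$(2.12b)\qquad D_u\theta=n\left(-\frac{\lambda\xi}r+\kappa N(ieq-\mathfrak m^2r)\phi\right).$$

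LEMMA 4. *The strip $S$ lies in both developments. In $S$ both solutions satisfy*

$$\kappa+M+|\lambda|\le C,\qquad r=R+O(\delta),\qquad N=1+O(\delta),$$

$$\phi\lesssim w,\qquad q\lesssim w,\qquad \xi\lesssim W,\qquad \theta\lesssim1 .$$

*Moreover, the unperturbed solution has $\Omega^2(u_0,v)=(1+o(1))h$ uniformly for $V\le v\le V+\delta$.*

*Proof.* The functions $\kappa$ and $M$ are bounded on the end of $\Sigma$, nonincreasing in $u$, and nonnegative by Lemma 1. Hence $|\partial_vr|\le C(1+1/r)$ wherever the solution exists in $S$. It follows that $|r-R|\le C\delta$ and $|\lambda|\le C$. In particular $r\ge r_0/2$. By Lemma 2 the perturbed ray $u=u_0$ cannot end at any $v\le V+\delta$. So $S$ lies in the perturbed development, and the two solutions agree on $v=V$.

At the base points we have $\phi,q\lesssim w$, $\xi\lesssim W$ and $N=1+O(\delta)$, by Lemma 3, (1.7) and (2.8). Suppose that $|\theta|\le\delta^{-1/2}$ in $S\cap\{v\le v'\}$. Integrating the equations for $\partial_v\phi$ and $\partial_vQ$ from the base points gives $\phi\lesssim w$, and then $q\lesssim w$. Consequently

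$$P\lesssim w^2,\qquad (ieq\pm\mathfrak m^2r)\phi\lesssim w^2 .$$

Now (2.11a) gives $N=1+O(\delta)$, and (2.11c) gives $\xi\lesssim W$. By (2.12b), $D_u\theta\lesssim nW^2$. Integrating from $\Sigma$ and using (2.10), we find $\theta\lesssim1$, which by (2.6) improves the supposition. On $v=V$ the same integration needs only the bounds at the base points. By continuity the estimates hold throughout $S$.

Finally, for the unperturbed solution,

$$\log\kappa(u_0,v)=\log\kappa(-v,v)-\int_{-v}^{u_0}\frac{n|\xi|^2}{rN}\,du .$$

The first term on the right converges, by (1.9). The part $u<-V$ of the integral is $O(\delta)$. For $u\ge-V$, (2.11c) now gives $\xi(u,v)=\xi(u,V)+O(\delta w)$, so the integrand differs from its value at $v=V$ by $O(\delta nW^2)$. Thus $\kappa(u_0,v)/\kappa(u_0,V)\to1$, and the last assertion follows. ∎

The next lemma shows that the pulse arrives with its original amplitude. Let

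$$\alpha(v)=-e\int_{-v}^{u_0}A_u(u,v)\,du .$$

This real function depends only on the unperturbed solution.

LEMMA 5. *On $S\cap\{u=u_0\}$,*

$$\Delta\theta=a\eta\exp(i\alpha(v))\,\chi\!\left(\frac{v-V}\delta\right)+O(a\delta),\qquad |\Delta r|+|\Delta\log\Omega^2|\lesssim a\delta .$$

*Proof.* Put

$$\varepsilon=a+\sup_S\left(|\Delta\theta|+|\Delta\log\kappa|+|\Delta M|\right),$$

$$E=|\Delta r|+|\Delta\log N|+\frac{|\Delta\phi|+|\Delta q|}w+\frac{|\Delta\xi|}W .$$

By Lemma 4, $|\Delta\kappa|\le C|\Delta\log\kappa|$, and

$$\Delta P\lesssim w^2E,\qquad \Delta\big((ieq\pm\mathfrak m^2r)\phi\big)\lesssim w^2E,\qquad \Delta\lambda\lesssim E+|\Delta\log\kappa|+|\Delta M| .$$

Taking differences in (2.11), we obtain

$$|\partial_v\Delta r|+|\partial_v\Delta\log N|\lesssim\varepsilon+E,\qquad |\partial_v\Delta\phi|+|\partial_v\Delta q|+|\partial_v\Delta\xi|\lesssim w(\varepsilon+E).$$

At the base points, $E=0$ if $u\ge-V$, while $E\lesssim a$ if $u<-V$, by (2.8). Gronwall's inequality, (2.6) and (2.10) give

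$$(2.13)\qquad E\lesssim\delta\varepsilon+a\,\mathbf 1_{\{u<-V\}},\qquad \int_{-v}^{u_0}nW^2E\,du\lesssim\delta\varepsilon .$$

Also $\partial_v\Delta A_u\lesssim nw^2\varepsilon$, whence $\Delta A_u\lesssim nw^2\delta\varepsilon$.

Taking differences in (2.12a), we obtain

$$\partial_u\Delta\log\kappa\lesssim nW^2E,\qquad \partial_u\Delta M\lesssim nW^2(E+|\Delta\log\kappa|).$$

Integration from $\Sigma$, with (2.8) and (2.13), gives in turn

$$(2.14)\qquad \Delta\log\kappa\lesssim\delta\varepsilon,\qquad \Delta M\lesssim\delta\varepsilon .$$

Let $D_u$ now denote the unperturbed covariant derivative. Then $D_u\Delta\theta$ equals the difference of the right sides of (2.12b), minus $ie\tilde\theta\,\Delta A_u$. Hence $D_u\Delta\theta\lesssim nW^2(E+\delta\varepsilon)$, and

$$(2.15)\qquad \Delta\theta(u,v)=a\eta\,\chi\!\left(\frac{v-V}\delta\right)\exp\left(-ie\int_{-v}^uA_u\,du'\right)+O(\delta\varepsilon).$$

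From (2.14) and (2.15), $\varepsilon\le2a+O(\delta\varepsilon)$. By (2.6), $\varepsilon\le4a$. The lemma follows from (2.13)–(2.15). ∎

*Proof of Theorem 2.1.* Every neighborhood of $\vartheta$ contains all data which agree with $\vartheta$ on a sufficiently large compact set and are sufficiently close to it in some norm $\|\cdot\|_{p',j'}$ with finite indices. Fix these indices. We choose $a$ and $\delta$ so that (2.6) holds and

$$(2.16)\qquad aV^{p'}\delta^{-j'}\to0,\qquad a^2h^{-k}\to\infty .$$

*Case* (a). Here $\Lambda=\log(1/h)$ and $V^{p'}\le h^{-p}$. Take $\delta=h^\beta$ and $a=h^{p+(j'+1)\beta}$, with $\beta>0$ so small that $2p+2(j'+1)\beta<k$.

*Case* (b). Here $\Lambda$ and $V$ grow more slowly than any positive power of $1/h$. Take $\delta=h^\beta$ and $a=h^{(j'+1)\beta}$, with $\beta=1/(j'+2)$.

*Case* (c). Here $\Lambda\le C/h$. Take $\delta=h^{\gamma_0+1}$ and $a=h^{p+1}\delta^j$, and let $k_0$ be the least integer exceeding $2(p+1)+2j(\gamma_0+1)$.

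By (2.9), $\tilde\vartheta$ lies in the given neighborhood for large $V$. It remains to estimate its curvature. From now on we work on the ray $u=u_0$.

Let $v_*=V+\delta/2$. Choose $\eta$ so that $\theta(u_0,v_*)$ is a nonnegative multiple of $\eta\exp(i\alpha(v_*))$. Let $z$ and $\tilde z$ be the values of $|\theta|/(r\Omega^2)$ at $v_*$ for the two solutions, and put $b=a/h$. Note that $z\le C$: since $L^{k-2}f$ is bounded on an interval of finite affine length, so are $f$ and its intermediate derivatives. By Lemma 5 and the bound $\theta\lesssim1$,

$$\tilde z=\frac{|\theta|+a+O(a\delta)}{r\Omega^2}\,(1+O(a\delta))=z+\frac{(1+o(1))\,a}{r\Omega^2}\ge z+cb .$$

Regard $f$ and $\tilde f$ as functions of their affine parameters, normalized to vanish at $v=V$. Let $s_*$ and $\tilde s_*$ be the parameters of $v_*$. We have shown that

$$(2.17)\qquad \tilde f(\tilde s_*)-f(s_*)=\tilde z^2-z^2\ge c\,b(z+b).$$

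By Lemmas 4 and 5, the unperturbed ray crosses $S$ in affine length $(1+o(1))h\delta$, and

$$s_*=\left(\tfrac12+o(1)\right)h\delta,\qquad \sigma:=\tilde s_*-s_*=O(ha\delta^2).$$

Suppose that $|\tilde f^{(k-2)}|\le B$ on $[0,\tilde s_*]$ for arbitrarily large $V$. The smooth functions $f$ and $\tilde f$ agree for $s\le0$. Taylor's formula and (2.16) therefore give

$$(2.18)\qquad |\tilde f(\tilde s_*)-f(\tilde s_*)|\le(B+C)h^{k-2}=o(b^2).$$

We claim that

$$(2.19)\qquad f(\tilde s_*)-f(s_*)=o\big(b(z+b)\big).$$

If $k=2$ or $k=3$, the left side is bounded by $Ch^{k-2}=o(b^2)$, because $|\sigma|\le h$. If $k\ge4$, then $|f''|\le C$. Since $f\ge0$, Taylor's formula at $s_*\pm\tau$ gives

$$|f'(s_*)|\le z^2/\tau+C\tau\qquad\text{for }0<\tau\le h\delta/4 .$$

Take $\tau=\min\{z,h\delta/4\}$, or let $\tau\to0$ if $z=0$. This yields $|f'(s_*)|\le Cz/(h\delta)$. Therefore

$$|f(\tilde s_*)-f(s_*)|\le\frac{Cz|\sigma|}{h\delta}+C\sigma^2=O(h\delta\,bz)+O(h^4\delta^4b^2),$$

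which proves (2.19).

Together, (2.18) and (2.19) contradict (2.17). Hence for all large $V$ in the sequence, $|\tilde f^{(k-2)}|>B$ somewhere on $[0,\tilde s_*]$. ∎

## 3. The extension theorem

A *future $C^k$ extension* of $\mathcal M$ is a smooth isometric embedding of $\mathcal M$ into a connected 4-manifold with a $C^k$ Lorentzian metric, such that the *future boundary* $\partial^+\mathcal M$ is nonempty. This boundary consists of the points outside $\mathcal M$ which are end points of timelike curves that otherwise lie in $\mathcal M$ and are future directed there. No symmetry and no field equation are imposed on the extension.

We recall Proposition 2.2 and Remark 2.5 of [13], in the numbering of the arXiv version.

THEOREM\*\*. *Each point of $\partial^+\mathcal M$ is the origin of a chart $(-\epsilon_0,\epsilon_0)\times(-\epsilon_1,\epsilon_1)^3$ of the extension, with $\partial_0$ future directed and timelike, in which there is a Lipschitz function $G$ with the following properties. The region $x^0<G(x^1,x^2,x^3)$ lies in $\mathcal M$, to the future of $\Sigma$. The graph of $G$ passes through the origin, lies in $\partial^+\mathcal M$, and is achronal in the chart.*

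When there is one end, let $u_\Gamma$ be the supremum of $u$ on $\Gamma$. An incoming ray $v=v_0$ is said to *end on the central Cauchy horizon* if $v_0>u_\Gamma$ and the ray reaches $u=u_\Gamma$ with a positive limit of $r$. This horizon is the component $\mathcal{CH}_\Gamma$ of [8].

The following reduction to radial rays uses the method of continuing the Killing fields, due to Dafermos and Rendall [4]; compare also [10].

THEOREM 3.1. *Consider a future $C^k$ extension, $k\ge2$, of the development of an admissible datum. Let $U$ be a neighborhood of a point of $\partial^+\mathcal M$. Then there is a nonempty open interval of outgoing rays, or of incoming rays, each of which lifts to a null geodesic leaving $\mathcal M$ at a point of $U$, with the following properties.*

(i) *If the rays are outgoing, they are regular of order $k$.*

(ii) *If they are incoming and there are two ends, the reflection $\rho\mapsto-\rho$ turns them into outgoing rays regular of order $k$.*

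(iii) *If they are incoming and there is one end, they end on the central Cauchy horizon.*

*Proof.* We work in the chart of Theorem\*\*, inside $U$ and near the origin. Let $Y_1,Y_2,Y_3$ be the standard generators of the rotations. In $\mathcal M$ their span has dimension at most two, and their Gram matrix has eigenvalues $r^2,r^2,0$.

The second derivative of a Killing field is a contraction of the field with the curvature. So along the $x^0$-lines the pairs $(Y_i,\nabla Y_i)$ satisfy a linear ordinary differential equation whose coefficients are continuous in the whole chart. It follows that $Y_i$, $\nabla Y_i$ and $r$ extend continuously to the graph.

We first show that $r$ cannot vanish on an open piece of the graph. Suppose that it does. At a point of that piece the $Y_i$ span a totally null subspace, which has dimension at most one. After a rotation of the basis, $Y_1=Y_2=0$ at the point. Then also $Y_3=\pm[Y_1,Y_2]=0$ there. Thus all the $Y_i$ vanish on the piece.

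By Rademacher's theorem the piece contains a point where $G$ is differentiable. Since $Y_1$ is $C^1$ up to the Lipschitz boundary, $\nabla Y_1$ annihilates the tangent hyperplane at that point. Being antisymmetric and of rank at most one, it vanishes. The differential equation now shows that $Y_1$ and $\nabla Y_1$ vanish at a point of $\mathcal M$. Then $Y_1\equiv0$, which is absurd.

We may therefore choose a point $x_*\in U$ of the graph where $r>0$ and $G$ is differentiable. Near $x_*$, on and below the graph, the $Y_i$ span a continuous field of spacelike 2-planes. Let $X_1,X_2$ be its two future null normals, normalized by $dx^0(X_i)=1$.

By achronality, the kernel of $dx^0-dG$ at $x_*$ contains no timelike vector. This covector is therefore positive on every future timelike vector, in particular on $X_1+X_2$. Say that it is positive on $X_1$. The geodesic from $x_*$ with tangent $X_1$ then lies strictly above the graph at small positive values of its parameter. Fix one such value.

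The Christoffel symbols are $C^1$. Hence the geodesic with tangent $X_1$ from any point below the graph and sufficiently close to $x_*$ is also above the graph at that value. Up to its first meeting with the graph it is a radial null geodesic of $\mathcal M$, of finite affine length, along which $r$ is bounded below. At that meeting it leaves $\mathcal M$. The Ricci curvature along it is a $C^{k-2}$ function of the affine parameter, up to and including the end point. As the starting point ranges over a small ball, we obtain an open interval of rays of one family. Statements (i) and (ii) now follow from Lemma 2.

For (iii), let the ray $v=v_0$ end at $u=u_1$, with $r\ge r_1>0$ along it. Necessarily $u_1\le u_\Gamma$. Suppose that $u_1<u_\Gamma$. Then $u_1<v_0$, since the ray does not meet $\Gamma$. The outgoing ray $u=u_1$ exists and ends at some $v\le v_0$. By Lemma 2, $r$ takes arbitrarily small values toward its future end. So it contains a point $(u_1,v')$, $v'<v_0$, where $r<r_1$ and $\lambda<0$.

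The same inequalities hold at $(u,v')$ for $u$ slightly less than $u_1$. By (1.3b), $r(u,v_0)<r_1$, a contradiction. Hence $u_1=u_\Gamma\le v_0$. The last inequality is strict because $v_0$ ranges over an open interval. ∎

## 4. The set of extendible data

The space $\mathcal D^{p,j}$ is completely metrizable. To see this, adjoin $(\psi,\pi,K)$ to the components of a datum. We obtain a point in the product of a Fréchet space of smooth invariant fields on $\Sigma$ and the Fréchet space defined by (1.6). Positivity of the metric and admissibility are countable intersections of open conditions. Within the resulting $G_\delta$ set, the constraints, the normalization $r=|\rho|$ and the definitions of $\psi,\pi,K$ are closed conditions. Thus Baire's theorem applies to $\mathcal D^{p,j}$.

For rational $u_0$ and integers $k\ge2$, $B\ge1$, let $\mathcal U(u_0,k,B)$ be the set of data whose development contains a point $(u_0,v)$, $v>|u_0|+1$, at which $|L^{k-2}f|>B$. The past of such a point meets $\Sigma$ in a compact set. By Cauchy stability, $\mathcal U(u_0,k,B)$ is therefore open. Its boundary is consequently closed and nowhere dense. Put

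$$(4.1)\qquad \mathcal E=\bigcup_{u_0,k,B}\partial\,\mathcal U(u_0,k,B).$$

When there are two ends, we add to $\mathcal E$ its image under the reflection $\rho\mapsto-\rho$, which is a homeomorphism of $\mathcal D^{p,j}$. The complement $\mathcal G$ of $\mathcal E$ is a dense $G_\delta$ set.

Suppose that $\vartheta$ has a ray with rational label $u_0$ which is regular of order $k$, and that one of the hypotheses (a), (b), (c) of Theorem 2.1 holds. For large $B$, $\vartheta$ does not belong to $\mathcal U(u_0,k,B)$. By Theorem 2.1 it belongs to the closure of that set. Hence $\vartheta\in\mathcal E$.

On the other hand, each interval of rays furnished by Theorem 3.1 contains a ray with rational label. So for $\vartheta\in\mathcal G$, alternatives (i) and (ii) of that theorem are impossible under hypothesis (a) or (c). In every case, they can occur only if the rays with rational labels in the interval are degenerate. This establishes the main result.

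THEOREM 4.1. *Let $e\in\mathbb R$, $\mathfrak m\ge0$, $0\le p\le\infty$ and $2\le j\le\infty$. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal D^{p,j}$ such that the maximal development of every datum in $\mathcal G$ has the following properties.*

1. *Let $\Sigma$ have two ends and let $\mathfrak m=0$. Then there is no future $C^k$ extension for any integer $k\ge2$ with $k>2p$. In particular, there is no future $C^2$ extension if $p<1$, and no smooth future extension if $p<\infty$.*

2. *Let $\Sigma$ have two ends, let $\mathfrak m$ be arbitrary, and let $p$ and $j$ be finite. Then there is no future $C^k$ extension for $k\ge k_0(p,j)$.*

3. *Let $\Sigma$ have two ends, with $\mathfrak m$, $p$ and $j$ arbitrary. Then in any future $C^2$ extension, every point of $\partial^+\mathcal M$ is a limit of end points of radial null geodesics lying over degenerate rays, these being outgoing for the datum or for its reflection.*

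4. *Let $\Sigma$ have one end. If the central Cauchy horizon is empty, statements 1–3 hold unchanged. In general, for the values of $\mathfrak m,p,j,k$ in statements 1 and 2, every future boundary point of a future $C^k$ extension is a limit of end points of radial null geodesics which end on the central Cauchy horizon.*
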